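\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem,fullpage}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\ti}{\widetilde}
\numberwithin{equation}{section}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Roman{introthm}}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}

\title{Elliptic generators and Heegaard spheres of Kleinian groups}
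\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose a Kleinian group is generated by $m$ elliptic elements and has no rotation axis of odd order. We prove that its quotient orbifold has a Heegaard splitting along a sphere with $2m$ cone points. Applied to Coxeter extensions, this gives a topological description of all non-elementary discrete $\PSL(2,\C)$ representations of the rank two free group without odd torsion. We also show that the bridge number of a link is the least number of meridians generating its $\pi$-orbifold group.
\end{abstract}

\tableofcontents

\section{Introduction}

The $\PSL(2,\C)$-character variety of the free group $\F_2$ can be divided in two ways: by the dynamics of the outer automorphism group, or by discreteness of the image. Minsky \cite{Min} showed that these divisions differ. On the dynamical side, Lee and Xu \cite{LX} and Series \cite{Ser} proved that primitive stability is equivalent to the Q-conditions of Bowditch \cite{Bow}. This paper is about the other side: which two-generator groups are discrete?

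A basic tool in \cite{LX}, as in the discreteness criteria of Gilman and Keen \cite{GK}, is the \emph{Coxeter extension}. An irreducible two-generator group has index at most two in a group generated by three half-turns. The question thus becomes part of a more general one, about Kleinian groups generated by $m$ elliptic elements.

Examples come from topology. Suppose an orbifold is split into two handlebodies by a sphere, and one of them is a ball containing $m$ trivial singular arcs. Then its group is generated by $m$ rotations. The difficulty is to go in the other direction, from generators to an embedded sphere. We do this under a parity hypothesis.

Call a Kleinian group \emph{even} if the pointwise stabilizer of every rotation axis has even order. A \emph{Heegaard sphere} is a sphere that splits the quotient orbifold into two orbifold compression bodies (Definition~\ref{def:heegaard}).

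\begin{introthm}\label{I}
Let $G$ be an even Kleinian group generated by $m\ge1$ elliptic elements. Then $\H^3/G$ has a Heegaard sphere with $2m$ cone points.
\end{introthm}

There is no hypothesis on volume, on injectivity radius, or on the size of the orders. For two-generator groups we obtain the following.

\begin{introthm}\label{II}
Let $\rho:\F_2\to\PSL(2,\C)$ have discrete non-elementary image $\Gamma$ with no element of odd prime order, and let $G$ be the Coxeter extension of $\Gamma$. Then $\H^3/G$ has a Heegaard sphere with six cone points.

More generally, let $\Gamma$ be a Kleinian group with no element of odd prime order, generated by $n$ elements that are all inverted by one half-turn $Q$. Then $\H^3/\langle\Gamma,Q\rangle$ has a Heegaard sphere with $2n+2$ cone points. If $\Gamma$ is torsion-free, this sphere lifts to a Heegaard surface of genus $n$ in $\H^3/\Gamma$.
\end{introthm}

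Both theorems follow from a topological one. Let $L$ be a properly embedded $1$-manifold in a compact connected orientable $3$-manifold $N$. Put
\[
\W(N,L)=\pi_1(N\setminus L)\big/\langle\!\langle\,\mu^2 \mid \mu\text{ a meridian of }L\,\rangle\!\rangle .
\]
For a link in $S^3$ this is the $\pi$-orbifold group of Boileau and Zimmermann \cite{BZim}.

\begin{introthm}\label{III}
Suppose that every meridian is non-trivial in $\W(N,L)$, and that $\W(N,L)$ is generated by $m\ge1$ meridians. Then $(N,L)$ has a Heegaard sphere meeting $L$ in $2m$ points.
\end{introthm}

In particular, the bridge number of a link is the least number of meridians that generate its $\pi$-orbifold group (Corollary~\ref{cor:bridge}).

\begin{remark}
(a) The closest earlier results concern two generators. Agol's classification of the Kleinian groups generated by two parabolics is proved in \cite{AOPSY}. Martin and Schillewaert \cite{MS} treat groups generated by two elliptics of even order. Boileau and Weidmann \cite{BW} describe the two-generator $3$-manifolds that contain essential tori. For recent work on two-generator groups and tunnel number one, see Elzenaar \cite{Elz}. Without a symmetry, rank does not determine Heegaard genus, as was shown by Boileau and Zieschang \cite{BZie} and, for hyperbolic manifolds, by Li \cite{Li}.

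\noindent(b) The $\pi$-orbifold group is a quotient of the link group. So Corollary~\ref{cor:bridge} is a strong form of the equality between bridge number and meridional rank asked for by Cappell and Shaneson. See \cite{BZim} for two meridians, and \cite{BKP} and \cite{GGLW} for recent work on that question.

\noindent(c) If $N$ is a homotopy sphere and $L$ is an unknot in a ball, Theorem~\ref{III} says that $N$ is $S^3$. Thus the theorem contains the Poincar\'e conjecture, proved by Perelman. Our proof does not use geometrization. Its essential step is Theorem~\ref{thm:uncross}, and we have written that step out in full.

\noindent(d) We do not treat axes of odd order, and we do not claim that the given generators come from the sphere we find.
\end{remark}

Here is the idea of the proof. The generators give a singular sphere $Y$ that fills $N$. We can arrange that $Y$ is \emph{complete}: all of its double curves can be reached from its branch points, by following double curves and passing through triple points. We then cut and paste $Y$ along its double curves, keeping it a complete sphere.

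If a sheet crosses itself near a vertex, one crossing can be removed. If no sheet does, we go to the first vertex at which two different sheets, already connected to each other, cross. A planar argument shows that cutting and pasting along earlier contacts, on one side of the sphere only, turns this into a self-crossing. So all crossings can be removed. Completeness then shows that both sides of the embedded sphere are compression bodies.

Cutting and pasting along double curves goes back to Dehn; see Papakyriakopoulos \cite{Pap}. Pushing a branch point is used in Gabai's theorem on maps between surfaces \cite{Gab}. Completeness is modelled on Stallings's folding \cite{Sta} and on Po\'enaru's equivalence relation forced by singularities \cite{Poe}. Dunwoody \cite{Dun} has proposed a different way of replacing singular spheres by embedded ones, using patterns. None of these results is used below.

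\bigskip

In Section~\ref{sec:2} we fix terminology for orbifolds. In Section~\ref{sec:3} we introduce diagrams and their states, and describe the basic move. In Section~\ref{sec:4} we remove the crossings, and in Section~\ref{sec:5} we build the initial singular sphere. The theorems are proved in Section~\ref{sec:6}. We work in the piecewise linear category.

\section{Orbifolds and Heegaard spheres}\label{sec:2}

\subsection{Compression bodies}

Let $\Or$ be a compact orientable $3$-orbifold. An \emph{elementary piece} is either the quotient of a $3$-ball by a finite group of rotations, or a collar of a component of $\partial\Or$.

\begin{definition}\label{def:heegaard}
A suborbifold of $\Or$ is a \emph{compression body} if it can be reduced to a disjoint union of elementary pieces by successive cuts along properly embedded discs, each disjoint from $\partial\Or$ and with at most one cone point. A \emph{Heegaard sphere} is a topological sphere, transverse to the singular set and missing its vertices, that splits $\Or$ into two compression bodies.
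\end{definition}

We regard a pair $(N,L)$ as an orbifold by giving $L$ the order two. Its elementary pieces are balls, balls with one unknotted arc, and collars with vertical arcs.

\begin{lemma}\label{lem:bridge}
If $N$ is closed and $\Sigma$ is a Heegaard sphere of $(N,L)$, then each side of $\Sigma$ is a ball meeting $L$ in a trivial tangle.
\end{lemma}

\begin{proof}
Undo the cuts. A side is obtained from balls by gluing along discs, so it is a handlebody. Its boundary is a sphere, so each gluing joins two different components. Gluing two trivial tangles along discs with at most one marked point gives a trivial tangle.
\end{proof}

\subsection{Two results from the literature}

The following are needed only to pass from Theorem~\ref{III} to Kleinian groups.

\begin{theorem}[Tameness]\label{thm:tame}
If $G$ is a finitely generated Kleinian group, then $\H^3/G$ is the interior of a compact orbifold.
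\end{theorem}

This is due to Agol \cite{Ago} and Calegari and Gabai \cite{CG}; for groups with torsion see \cite{AOPSY}. By a Heegaard sphere of $\H^3/G$ we mean one of this compact orbifold.

\begin{theorem}\label{thm:good}
A compact orientable $3$-orbifold with no bad $2$-suborbifold is covered by a manifold.
\end{theorem}

This is a consequence of the orbifold theorem; see \cite{BMP}. When all orders are two, a bad $2$-suborbifold is a sphere with exactly one cone point.

\section{Diagrams and their states}\label{sec:3}

\subsection{Diagrams}

Fix a pair $(N,L)$ and an orientation of $N$. A \emph{diagram} is a compact $2$-polyhedron $Y$ in the interior of $N$, with finitely many \emph{vertices} and \emph{edges}, satisfying the following conditions.
\begin{enumerate}[label=\textup{(\roman*)},nosep,leftmargin=*]
\item Away from its vertices and edges, $Y$ is a surface transverse to $L$. We call its points on $L$ the \emph{punctures}.
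\item An edge is an open arc, disjoint from $L$, with two distinct vertices as endpoints. Along it $Y$ looks like two crossing planes, so it has four \emph{wings}.
\item Near a vertex, $Y$ is the cone on a connected $4$-valent graph in a small sphere. The nodes of this graph correspond to the edges at the vertex.
\item A vertex is either \emph{ordinary}, meaning that it is not on $L$, or a \emph{pole}. At a pole the graph is a figure eight, and $L$ is the cone on two points, one in each lobe.
\end{enumerate}
We may subdivide an edge by a new ordinary vertex. The graph of such a vertex has two nodes joined by four arcs.

The \emph{regions} of $Y$ are the components of the complement of a regular neighborhood of $Y$. We say that $Y$ is \emph{filling} if every region is an elementary piece or a handlebody disjoint from $L$.

\subsection{States}

There are three ways to group the four wings of an edge into two pairs. One pairs opposite wings, and we call it \emph{crossing}. The other two are \emph{smooth}.

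A \emph{state} $s$ is a choice of pairing on every edge. It resolves each node into two \emph{strands}, and so resolves the graph at each vertex into closed curves, which we call \emph{circles}. Cut $Y$ along its edges, reglue the wings according to $s$, and cone off each circle separately. The result is a closed surface $\Sigma(s)$ that maps onto $Y$, with
\begin{equation}\label{eqn:chi}
\chi(\Sigma(s))=c-2\,\#\{\text{edges}\}+\#\{\text{circles}\}.
\end{equation}
Here $c$ does not depend on the state or on the subdivision. A subdivision vertex has two circles if the pairings on its two edges agree, and one circle if they differ.

Let $\E$ be a set of edges. At a vertex, declare two circles equivalent if they contain the two strands of an edge in $\E$. We call the classes of the equivalence relation so generated the \emph{$\E$-clusters}. They are the components of the graph in which only the nodes outside $\E$ are resolved. In particular, they do not depend on the pairings of the edges in $\E$.

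\begin{definition}\label{def:complete}
An edge is \emph{activated} by $\E$ at an ordinary endpoint $v$ if its two strands at $v$ lie in one $\E$-cluster. The set $\E$ is \emph{closed} if it contains every edge that it activates. The state is \emph{complete} if the only closed set is the set of all edges.
\end{definition}

Equivalently, the edges can be listed as $e_1,e_2,\dots$ so that each $e_i$ is activated by $\{e_1,\dots,e_{i-1}\}$. We call this an \emph{activation order}. Note that an edge is never activated at a pole.

\begin{definition}
A state $s$ is \emph{admissible} if it is complete, $\Sigma(s)$ is a sphere, and there is exactly one circle at each pole.
\end{definition}

\subsection{Switching an edge}

Let $s$ be admissible. Orient $\Sigma(s)$; this orients the wings and the circles. Along an edge $e$ exactly two pairings are compatible with the orientations of the wings. One is the pairing of $s$, and we denote the other by $p$.

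At either endpoint, changing to $p$ merges two circles if the strands of $e$ lie on different circles, and splits a circle in two if they lie on the same one. In the latter case the third pairing leaves a single circle.

\begin{lemma}\label{lem:switch}
Let $s$ be admissible and let $e$ be an edge from an ordinary vertex $v$ to a vertex $w$. Suppose that both strands of $e$ at $v$ lie on one circle, and that either
\begin{enumerate}[label=\textup{(\alph*)},nosep,leftmargin=*]
\item $e$ is crossing, or
\item $e$ is smooth, $w$ is ordinary, and this circle does not cross itself.
\end{enumerate}
Then $p$ is smooth. After subdividing $e$ if necessary, there is an admissible state that agrees with $s$ outside $e$, is smooth on every part of $e$, and has the pairing $p$ at each ordinary endpoint of $e$.
\end{lemma}

\begin{proof}
In case (a), $p$ is smooth because it differs from the crossing pairing. In case (b), if $p$ were crossing, it would split the circle into two closed curves on a sphere that cross exactly once, which is impossible. Let $p'$ be the other smooth pairing. There are three cases.

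\emph{Case 1: $w$ is ordinary, and the strands of $e$ at $w$ lie on different circles.} Put $p$ on $e$. We gain a circle at $v$ and lose one at $w$.

\emph{Case 2: $w$ is ordinary, and the strands of $e$ at $w$ lie on one circle.} Divide $e$ into three parts, with pairings $p,p',p$. We gain a circle at $v$, a circle at $w$, and one circle at each new vertex. We also gain two edges.

\emph{Case 3: $w$ is a pole.} Divide $e$ into two parts, with $p$ next to $v$ and $p'$ next to $w$. We gain a circle at $v$, a circle at the new vertex, and one edge. Since $e$ was crossing, $p'$ is the third pairing, so there is still one circle at $w$.

By \eqref{eqn:chi}, the Euler characteristic is unchanged in every case. Also, in every case each part of $e$ now has an ordinary endpoint at which its two strands lie on one circle. So the four wings of $e$ lie in one component of the new surface. Since only $e$ was altered, the new surface is connected. Hence it is a sphere.

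Finally, let $\E$ be closed for the new state. By the observation just made, $\E$ contains every part of $e$. So at the old vertices its clusters are the same as for $s$. Thus $\E$ gives a closed set for $s$, and it consists of all edges.
\end{proof}

\begin{remark}\label{rem:sphere}
Cases 2 and 3 reverse the orientation of part of the surface. On a surface of positive genus this could destroy orientability, which the next section needs. This is why we work with spheres.
\end{remark}

\section{Uncrossing}\label{sec:4}

\subsection{Removing all crossings}

\begin{theorem}\label{thm:uncross}
If a diagram has an admissible state, then some subdivision of it has an admissible state in which every edge is smooth.
\end{theorem}

\begin{proof}
Consider all admissible states on all subdivisions, and call such a state \emph{minimal} if it has the least number of crossing edges. By Lemma~\ref{lem:switch}(a):
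\begin{equation}\label{eqn:noself}
\text{in a minimal state, no circle at an ordinary vertex crosses itself.}
\end{equation}
Let $s$ be minimal, and suppose that it has a crossing edge. We shall construct a minimal state that violates \eqref{eqn:noself}.

\medskip
\emph{Step 1: the first crossing.} Take an activation order and delete from it the edges that end at poles. Such an edge is activated at its only ordinary endpoint, so it never joins two clusters there. Hence each term of the remaining list $e_1,e_2,\dots$ is still activated by its predecessors, and the final clusters at ordinary vertices are unchanged. Put $\E_i=\{e_1,\dots,e_i\}$, and let $u_i$ be an endpoint at which $e_i$ is activated by $\E_{i-1}$. From now on we consider only ordinary vertices.

Call a cluster \emph{crossed} if it contains both strands of a crossing edge. Every crossing edge is eventually activated, so some $\E_j$-cluster is crossed. Take the least such $j$. By \eqref{eqn:noself}, $j\ge1$.

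The edges $e_1,\dots,e_j$ are smooth, since a crossing edge can only be activated by a crossed cluster. The edge $e_j$ joins no new circles at $u_j$. So at its other endpoint $v$ it joins two distinct $\E_{j-1}$-clusters $C$ and $C'$ that cross each other.

On each vertex sphere, pull apart the two strands at every smooth node, and mark the node by a short \emph{chord} joining them. For $i<j$, an $\E_i$-cluster together with its chords from $\E_i$ is then a connected graph embedded in the sphere. Each face of this graph is a disc, bounded by a single closed walk.

\medskip
\emph{Step 2: signs.} The orientations of $N$ and $\Sigma(s)$ give every circle a transverse orientation. Call a smooth edge \emph{positive} if both of its sheets point toward the gap between them, and \emph{negative} if both point away from it. This can be read from the chord at either end of the edge.

We claim that each of $e_1,\dots,e_j$ is positive or negative. Suppose this holds for $e_1,\dots,e_{i-1}$, and consider a face of an $\E_{i-1}$-cluster. Its boundary walk passes from one circle arc to the next along positive or negative chords. So either all of its circle arcs point into the face, or all point out of it. We call the face positive or negative accordingly.

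At $u_i$ the chord of $e_i$ has both feet on one $\E_{i-1}$-cluster, and its interior lies in one face of that cluster. Hence $e_i$ has the sign of this face. This proves the claim. Reversing the orientation of $\Sigma(s)$ if necessary, we may assume that $e_j$ is positive. Signs will always refer to the state $s$.

\medskip
\emph{Step 3: switching the positive edges.} Replacing the pairing of a smooth edge by the other smooth pairing performs surgery on the circles along its chords. Suppose this is done for all positive edges of $\E_{i-1}$, and for no others. Every circle arc of an $\E_{i-1}$-cluster borders exactly one positive face, and the boundary walk of that face uses only positive chords. Therefore:
\begin{equation}\label{eqn:faces}
\text{the new circles are the boundary walks of the positive faces of the $\E_{i-1}$-clusters.}
\end{equation}

We now switch the positive edges among $e_1,\dots,e_j$, in that order. Suppose that we have reached a minimal state and that the next positive edge is $e_i$. Its chord at $u_i$ lies in a positive face of an $\E_{i-1}$-cluster and has both feet on the boundary of that face. By \eqref{eqn:faces}, both strands of $e_i$ at $u_i$ lie on one circle of the current state. By \eqref{eqn:noself}, this circle does not cross itself.

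So Lemma~\ref{lem:switch}(b) applies. It changes $e_i$ to the other smooth pairing at both endpoints. It creates no crossing edge, so the new state is again minimal.

\medskip
\emph{Step 4: a self-crossing.} At the vertex $v$, the interior of the chord of $e_j$ lies in a positive face $\Phi$ of $C$ and in a positive face $\Phi'$ of $C'$. Its foot on $C'$ lies in the open face $\Phi$, and its foot on $C$ lies in the open face $\Phi'$.

The graph $C'$ is connected, meets $\Phi$, and meets $C$. Hence it meets $\partial\Phi$. Now $\partial\Phi$ is connected, meets $\Phi'$, and meets $C'$. Hence it meets $\partial\Phi'$. The graphs $C$ and $C'$ meet only at crossing nodes, so the boundary walks of $\Phi$ and $\Phi'$ cross.

By \eqref{eqn:faces}, these two walks are circles of the state reached just before $e_j$ is switched. Switching $e_j$ merges them into one circle, which crosses itself. This contradicts \eqref{eqn:noself}.
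\end{proof}

\subsection{Smooth states give Heegaard spheres}

\begin{proposition}\label{prop:heegaard}
Suppose that $N$ is simply connected, that $Y$ is filling, and that $s$ is an admissible state in which every edge is smooth. Then $(N,L)$ has a Heegaard sphere that meets $L$ exactly in the punctures of $Y$.
\end{proposition}

\begin{proof}
Take a small ball around each vertex. Pull apart the two sheets along every edge, and cap the circles by disjoint discs in these balls. At a pole the single circle bounds the face of the figure eight that is not a lobe, so its disc can be chosen to miss $L$. We obtain an embedded sphere $\Sigma$ that meets $L$ exactly in the punctures. It separates $N$, since $N$ is simply connected. Let $V$ be one of its sides.

The components of the intersection of $V$ with the vertex balls will be called \emph{chambers}. A chamber is a ball. Its boundary consists of a connected planar surface $\Omega$ in the vertex sphere, together with one disc of $\partial V$ for each boundary circle of $\Omega$.

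If the gap of an edge $e$ lies in $V$, it is spanned by a rectangle $R_e$. Two sides of $R_e$ lie on $\Sigma$, and the other two are the chords of $e$. If we remove the chambers from $V$ and cut along all these rectangles, we get regions of $Y$.

We cut $V$ along the rectangles one at a time, in an activation order, extending some of the cuts into the chambers. After each cut the chambers will have the form just described, where now $\Omega$ is a component of the original surface cut along the earlier chords. Call the next chord \emph{closing} if both its feet lie on one boundary circle of its current surface $\Omega$.

The chord of $e$ at the endpoint where $e$ is activated is closing. Indeed, its feet lie on circles that are connected by earlier chords. Each circle separates the vertex sphere, so they are connected by earlier chords on the same side of these circles as the given chord. The resulting connected plane graph contributes only one boundary circle to each of its faces.

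A closing chord, together with an arc in the adjacent disc of $\partial V$, bounds a disc in its chamber. This disc divides the chamber into two chambers of the required form. There are now two possibilities.
\begin{enumerate}[label=\textup{(\roman*)},nosep,leftmargin=*]
\item Both chords of $e$ are closing. Then $R_e$ and the two chamber discs form a properly embedded disc, and we cut along it.
\item Only one chord is closing. Then $R_e$ and one chamber disc form a disc that meets $\partial V$ in a single arc of its boundary. Removing a neighborhood of this disc does not change the pair $(V,V\cap L)$ up to homeomorphism. In the chamber at the other end, two boundary discs are joined by a band into one.
\end{enumerate}

The only chambers that meet $L$ are at poles. Such a chamber contains an unknotted arc of $L$, and its surface $\Omega$ is a disc in which the chord separates the two ends of this arc. So the chord is closing, and its chamber disc can be taken to meet $L$ once. Each edge has at most one pole as an endpoint. Hence every disc in (i) meets $L$ at most once.

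At the end, every surface $\Omega$ is a face of the connected graph of its vertex, so it is a disc. Each chamber is then a collar on $\Omega$, with at most one vertical arc of $L$. So what remains of $V$ is homeomorphic to a disjoint union of regions of $Y$. Cutting the handlebodies among them into balls shows that $V$ is a compression body.
\end{proof}

\section{Constructing an admissible state}\label{sec:5}

\begin{proposition}\label{prop:exists}
Under the hypotheses of Theorem~\ref{III}, there is a filling diagram with $2m$ punctures that has an admissible state.
\end{proposition}

The proof occupies this section. Write $\W=\W(N,L)$. The meridians have order two in $\W$, so the universal cover of the orbifold $(N,L)$ is a simply connected manifold $\ti N$. The group $\W$ acts on it with quotient $N$, and the meridians act as half-turns about the components of the preimage of $L$.

\subsection{Spheres around vertices}

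Choose a triangulation $K$ of $N$ in which $L$ and $\partial N$ are full subcomplexes, fine enough that it lifts to a simplicial triangulation $\ti K$ of $\ti N$. Cone off each component of $\partial N$, and extend $L$ by coning. Deleting the cone points leaves $N$ with an open collar attached, which we identify with the interior of $N$.

Let $x_v$ be the barycentric coordinate of a vertex $v$ in the coned complex. For a vertex $v$ of $K$ and $0<t<1/5$, put
\[
F(v,t)=\{x_v=t\}.
\]
This is an embedded sphere. It meets $L$ in two points if $v\in L$, and misses $L$ otherwise. Two distinct spheres of this kind meet exactly when their vertices are adjacent, and then they meet in one circle, disjoint from $L$. Three meet exactly when their vertices span a triangle. No four meet.

\begin{lemma}\label{lem:regions}
Take finitely many spheres $F(v,t)$, at least one for each vertex of $K$. Then each region of their union is an elementary piece.
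\end{lemma}

\begin{proof}
Let $R$ be a component of the complement in the coned complex. On $R$, each $x_v$ with $v\in K$ stays in one of the intervals into which the chosen values of $t$ cut $[0,1]$. These conditions are convex in every simplex. Let $\sigma_0$ be the simplex, possibly empty, spanned by the vertices whose interval omits $0$.

If the interval of some vertex $v_0$ contains $1$, put $\sigma=\sigma_0$. Otherwise, since every point has a coordinate that is at least $1/4$, some cone point $v_0$ has positive coordinate throughout $R$. In that case let $\sigma$ be spanned by $\sigma_0$ and $v_0$.

In either case $R$ lies in the open star of $\sigma$. Shifting onto $v_0$ the weight of all vertices outside $\sigma$ moves $R$ into $R\cap\sigma$. So $R$ is star-shaped about an interior point of $\sigma$, and so is $R\cap L$ if it is non-empty. If this point is a cone point we get a collar. Otherwise we get a ball with at most one unknotted arc.
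\end{proof}

We shall use three kinds of \emph{pieces}. A \emph{plain sphere} is $F(v,t)$ with $v\notin L$. A \emph{football} is $F(v,t)$ with $v\in L$. A \emph{lens} is obtained from a football $F$ as follows.

Choose an arc $\alpha\subset F$ joining the two points of $F\cap L$, in general position with respect to the other pieces. Take a thin product neighborhood $F\times[-1,1]$ in which $L$ and the other pieces are vertical. Let $\eta:F\to[0,1)$ vanish exactly on $\alpha$. The lens is the union of the graphs of $\eta$ and $-\eta$. We regard it as the image of the sphere that double covers $F$ with branching over $F\cap L$. It crosses itself along $\alpha$, and the ends of $\alpha$ are poles.

A lens has no punctures. Replacing footballs by lenses changes the old regions only by an isotopy. It adds regions that are products of a planar surface with an interval and that miss $L$. So any finite union of pieces, with at least one piece at each vertex, is a filling diagram once its double curves are subdivided.

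\subsection{Ties}

The preimage of a piece in $\ti N$ is a $\W$-orbit of embedded spheres, each lying \emph{over} a vertex of $\ti K$, namely the vertex it surrounds. A football has one lift over each preimage of its vertex, and this lift is invariant under the half-turn fixing that preimage. A lens has two lifts over each preimage. They are exchanged by the half-turn, and we call them \emph{twins}.

Two lifted spheres are \emph{neighbors} if they lie over adjacent vertices. Neighbors meet in one circle. Three spheres over the vertices of a triangle have a common point.

We build a family of pieces one at a time. Each piece after the first comes with a \emph{tie}: the $\W$-orbit of one pair of neighbors, consisting of a lift of the new piece and a lift of an earlier piece. Thus the pieces and the ties form a tree. Given a lifted sphere $A$ and a vertex $\ti v$ adjacent to the vertex of $A$, we can always add a plain sphere or a lens that has a lift over $\ti v$ tied to $A$.

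Let the \emph{active} pairs be the smallest set of pairs of neighbors that contains the ties and satisfies the rule
\begin{equation}\label{eqn:rule}
\begin{gathered}
\text{if $A,B,C$ lie over the vertices of a triangle,}\\
\text{and $AB$ and $AC$ are active, then $BC$ is active.}
\end{gathered}
\end{equation}
This set is $\W$-invariant, and it can only grow when pieces are added.

\begin{lemma}\label{lem:active}
There is such a family, with exactly $m$ footballs and at least one piece at each vertex of $K$, in which every pair of neighbors is active.
\end{lemma}

\begin{proof}
Let $\mu_1,\dots,\mu_m$ be the generating meridians, and let $\ti v_i$ be a vertex fixed by $\mu_i$. Start with a football that has a lift over $\ti v_1$. For each $i>1$ choose a non-constant edge path from $\ti v_1$ to $\ti v_i$. Add a chain of tied spheres along it, beginning at that lift and ending with a football over $\ti v_i$. Add further chains so that every vertex of $K$ has a piece. All pieces other than these $m$ footballs, now and later, are plain spheres or lenses.

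Let $\Sp_0$ be the resulting set of lifted spheres, and consider the graph on $\Sp_0$ whose edges are the ties. One of its components meets every $\W$-orbit and contains a sphere fixed by each $\mu_i$. The $\mu_i$ generate $\W$, so this component is invariant. Hence the graph is connected.

A \emph{triangle move} on an edge path replaces one side of a triangle by the other two, or conversely. Any two edge paths in $\ti K$ with the same distinct endpoints differ by triangle moves. Indeed, $\ti K$ is simply connected, so they differ by triangle moves and by insertions and deletions of backtracks. A backtrack $v\,w\,v$ becomes $v\,w'\,v$ after two triangle moves whenever $v,w,w'$ span a triangle. The link of $v$ is connected, so a subpath $v\,w\,v\,x$ can be changed into one in which $v,w,x$ span a triangle. Two more moves then reduce it to $v\,x$. A backtrack at the end of a path is treated in the same way, using the preceding edge.

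Let $A,B\in\Sp_0$ be neighbors. They are joined by a chain of active pairs. Its underlying edge path can be changed by triangle moves into the single edge under $AB$, and we follow each move by a change of the chain. If the move deletes a vertex, we delete the sphere over it, and \eqref{eqn:rule} shows that the chain stays active. If the move inserts a vertex, we add a new sphere over that vertex, tied to the preceding sphere of the chain. By \eqref{eqn:rule} it forms an active pair with the following sphere. In the end $AB$ is active.

There are finitely many orbits of pairs of neighbors in $\Sp_0$. So after we add finitely many pieces, all of these pairs are active. Let $\Sp_0\subset\Sp_1\subset\cdots\subset\Sp_r$ record the additions, one piece at a time.

Suppose inductively that all pairs of neighbors in $\Sp_{k-1}$ are active, and let $A\in\Sp_k\setminus\Sp_{k-1}$. Then $A$ is tied to a sphere of $\Sp_{k-1}$. The link of the vertex of $A$ is connected, and $\Sp_{k-1}$ has a sphere over every vertex. So repeated use of \eqref{eqn:rule} shows that $A$ forms an active pair with each of its neighbors in $\Sp_{k-1}$. Two lifts of one piece are never neighbors. Hence all pairs of neighbors in $\Sp_k$ are active.
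\end{proof}

\subsection{Proof of Proposition~\ref{prop:exists}}

\begin{proof}
Let $Y$ be the union of the pieces given by Lemma~\ref{lem:active}. It is a filling diagram, and its punctures are the $2m$ points in which the footballs meet $L$.

Give every edge the crossing pairing. The resulting surface is a disjoint union of spheres, one for each piece, and there is one circle at each pole. For each tie, choose an edge on the corresponding double curve, divide it into three parts, and give the middle part a smooth pairing. By \eqref{eqn:chi}, this forms the connected sum of the two spheres. The ties form a tree, so we get a state $s$ for which $\Sigma(s)$ is a sphere.

Let $\E$ be a closed set of edges. If $\E$ contains one edge of a double curve, then it contains the next edge past any ordinary vertex, because the strands of these two edges lie on the same circles. So it contains the whole double curve.

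The smooth edges belong to $\E$, since their endpoints have only one circle. Hence the double curves of the ties lie in $\E$. If two of the three double curves through a triple point lie in $\E$, then the three circles there form one cluster, so the third double curve lies in $\E$ as well. This is rule \eqref{eqn:rule}. By Lemma~\ref{lem:active}, the double curves of all pairs of neighbors lie in $\E$.

It remains to consider the arc $\alpha$ of a lens at a vertex $v$. Let $w$ be a vertex of $K$ adjacent to $v$ along $L$. A piece at $w$ separates the two ends of $\alpha$, so it crosses $\alpha$ at a triple point. This point lifts to a common point of two twins and a neighbor of both. Two of its double curves lie in $\E$, and therefore so does $\alpha$. Thus $s$ is complete.
\end{proof}

\section{Proofs of the theorems}\label{sec:6}

\subsection{Proof of Theorem~\ref{III}}

\begin{proof}
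The group $\pi_1(N)$ is the quotient of $\W(N,L)$ by the meridians, so $N$ is simply connected. Proposition~\ref{prop:exists} gives a filling diagram with $2m$ punctures and an admissible state. By Theorem~\ref{thm:uncross}, we may assume that every edge is smooth. Proposition~\ref{prop:heegaard} then gives the required sphere.
\end{proof}

Boileau, Kitano and Nozaki \cite{BKN} study the preorder on links defined by epimorphisms of $\pi$-orbifold groups, and its relation to the bridge number $b(L)$. Theorem~\ref{III} has the following consequence.

\begin{corollary}\label{cor:bridge}
For every link $L\subset S^3$, the number $b(L)$ is the least number of meridians that generate $\W(S^3,L)$. If $\W(S^3,L)$ surjects onto $\W(S^3,L')$ and the double branched cover of $L'$ is aspherical, then $b(L)\ge b(L')$.
\end{corollary}

\begin{proof}
Meridians are non-trivial in $\W(S^3,L)$, as the double branched cover shows. The group is generated by $b(L)$ meridians. The converse follows from Theorem~\ref{III} and Lemma~\ref{lem:bridge}.

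For the second statement, $\W(S^3,L')$ is generated by at most $b(L)$ involutions. It acts on a contractible manifold, so by Smith theory each involution has a fixed point. Hence each is a meridian.
\end{proof}

\subsection{Proof of Theorem~\ref{I}}

\begin{proof}
By Theorem~\ref{thm:tame}, $\H^3/G$ is the interior of a compact orbifold $\Or$. Remove small open cone neighborhoods of the vertices of its singular set. Let $N$ be the underlying manifold of what remains, and let $L$ be its singular set. Removing these neighborhoods does not change the orbifold group, so
\[
G=\pi_1(N\setminus L)\big/\langle\!\langle\,\mu^{k(\mu)}\,\rangle\!\rangle ,
\]
where $k(\mu)$ is the order of the component of $L$ that $\mu$ encircles.

Every elliptic element is a power of a meridian, so $G$ is generated by $m$ meridians. All the numbers $k(\mu)$ are even, so $G$ surjects onto $\W(N,L)$, taking meridians to meridians.

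No sphere in $N$ meets $L$ transversely in exactly one point, because $\Or$ is covered by a manifold. By Theorem~\ref{thm:good}, the orbifold $(N,L)$ with all orders equal to two is also covered by a manifold. So every meridian is non-trivial in $\W(N,L)$.

Theorem~\ref{III} now gives a Heegaard sphere of $(N,L)$ that meets $L$ in $2m$ points. Restore the original orders and the cone neighborhoods. Each elementary piece remains elementary: the collar of the link of a vertex, together with the restored cone, is the quotient of a ball by a finite group. The cutting discs still have at most one cone point. So the sphere is a Heegaard sphere of $\Or$.
\end{proof}

\subsection{Proof of Theorem~\ref{II}}

\begin{proof}
Let $\Gamma=\langle A_1,\dots,A_n\rangle$ with $QA_iQ=A_i^{-1}$ for all $i$, and put $G=\langle\Gamma,Q\rangle$. Then $\Gamma$ has index at most two in $G$, so $G$ is discrete. An element of odd order in $G$ lies in $\Gamma$. Hence every rotation axis of $G$ has order a power of two, and $G$ is even.

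The group $G$ is generated by $Q,QA_1,\dots,QA_n$, each of which is a half-turn or trivial. Replace any trivial one by $Q$. Theorem~\ref{I} then gives a Heegaard sphere with $2n+2$ cone points.

If $\Gamma$ is torsion-free, then $\H^3/\Gamma\to\H^3/G$ is a double cover branched over the whole singular set. The sphere lifts to a connected surface of genus $n$. Elementary pieces lift to balls and collars, and cutting discs lift to discs. So both sides of the lifted surface are compression bodies.

Finally, a non-elementary two-generator group $\langle A_1,A_2\rangle$ is irreducible. Hence there are half-turns $P,Q,R$ with $A_1=PQ$ and $A_2=QR$; see \cite[Section 3.2]{LX}. The half-turn $Q$ inverts both generators, and $\langle\Gamma,Q\rangle=\langle P,Q,R\rangle$ is the Coxeter extension. So the first statement is the case $n=2$.
\end{proof}

\subsection{On odd torsion and non-discrete representations}

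Evenness enters when we pass to the quotient $\W(N,L)$. There the relation $\mu^2=1$ is carried by a lens, whose circle at a pole can be smoothed so that it no longer surrounds $L$. A circle that winds an odd number of times around $L$ cannot be smoothed in this way.

\begin{question}
Does Theorem~\ref{I} have an analogue, perhaps with an explicit list of exceptions, for groups with axes of odd order?
\end{question}

Discreteness enters through the finiteness of the diagram. For a representation with dense image there are infinitely many double curves, and there need be no minimal state. For this reason our method does not settle the following higher genus form of Bowditch's conjecture.

\begin{question}
Is every representation of a closed orientable surface group into $\PSL(2,\C)$ that satisfies the Q-conditions on simple closed curves quasi-Fuchsian?
\end{question}

\end{document}
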